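\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\d{\delta}
\def\e{\epsilon}
\def\s{\sigma}
\def\cost{{\rm cost}}
\def\fix{{\rm fix}}
\def\Alt{{\rm Alt}}
\def\pf{{\it Proof. }$\;\;$}
\def\no{\noindent}
\def\hal{\unskip\nobreak\hfil\penalty50\hskip10pt\hbox{}\nobreak
\hfill\vrule height 5pt width 6pt depth 1pt\par\vskip 2mm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}

\title{Sharp product decompositions in finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite simple group $G$ is known to be a product of at most $c\log|G|/\log|A|$ conjugates of any subset $A$ with $|A|\ge2$, where $c$ is an unspecified constant. We obtain the optimal constant $1+o(1)$ for small subsets of all finite simple groups. For groups of Lie type and all subsets of size $|G|^{o(1)}$ we obtain $4+o(1)$, and the optimal constant $2+o(1)$ for covering almost all of $G$. We also prove a character bound for classical groups with asymptotically optimal exponent, and settle the Fast Growth Conjecture of Gill, Lifshitz, Pyber and Szab\'o.
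\end{abstract}

Let $G$ be a (non-abelian) finite simple group and $A\subseteq G$ with $|A|\ge2$. Write $N(A)$ for the least number of conjugates of $A$ whose product is $G$, write $\kappa(G)$ for the least size of a nontrivial conjugacy class, and put $L=\log|G|/\log|A|$. Our aim is the following result.

\vspace{2mm}
\no {\bf Main Theorem } {\it For every $\e>0$ there are $\d>0$ and $C$ such that the following hold for all $G$ and $A$.
\begin{itemize}
\item[{\rm (i)}] If $|A|\le\kappa(G)^\d$, then $N(A)\le(1+\e)L$.
\item[{\rm (ii)}] If $G$ is of Lie type, then $N(A)\le(4+\e)L+C$, and some product of at most $(2+\e)L+C$ conjugates of $A$ has size at least $(1-\e)|G|$.
\end{itemize}
Moreover, if $G$ is of Lie type of rank $r$, then $N(A)\le L+\log_2L+c(r)$.}

\vspace{2mm}

Counting gives $N(A)\ge L$, so (i) determines $N(A)$ asymptotically. Some restriction on $|A|$ is needed there. If $A$ is the class of transvections in $SL_n(2)$ with $n$ large, then $|A|=\kappa(G)$ and $L\sim n/2$. But $x-1$ has rank at most $k$ for $x\in A^k$, so $(1-o(1))n$ factors are needed to cover even half of the group. This also shows that the constant $2$ in (ii) is optimal. We do not know whether $4$ can be lowered to $2$, and for subsets of alternating groups outside the range of (i) we do not improve on the known bound.

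Liebeck, Nikolov and Shalev \cite{LNS} conjectured that
\begin{equation}\label{lns}
N(A)\le c_0L
\end{equation}
for an absolute constant $c_0$; for normal subsets this is a theorem of Liebeck and Shalev \cite{LS1}. It was shown in \cite{LNS} that $N(A)\le\max(3,L^{c(r)})$ in rank $r$, and that $N(A)=O(\log|G|)$ in general. Gill, Pyber, Short and Szab\'o \cite{GPSS} obtained $N(A)\le c(r)L$. The conjecture was finally proved in the companion papers of Gill, Lifshitz, Pyber and Szab\'o \cite{GLPS} and Lifshitz \cite{Lif}, which give no value for $c_0$. We use (\ref{lns}), but only in error terms. A sharp result of this kind in a special case is Waksman's permutation network \cite{Wak}, which expresses $S_n$ as a product of $(1+o(1))\log_2n!$ conjugates of $S_2$.

\medskip

We begin with some reductions and notation. For $X\subseteq G$, let $\cost(X)$ be the least $k$ such that $X\subseteq g_0Ag_1\cdots Ag_k$ for some $g_i\in G$. The latter set is a translate of a product of $k$ conjugates of $A$, so $N(A)=\cost(G)$. Clearly $\cost(XY)\le\cost(X)+\cost(Y)$, and costs are unchanged by translating $X$ or $A$ on either side. So we may assume that $1\in A$. If $y$ is conjugate to $x^{\pm1}$ with $x\in A$, then $\cost\{1,y\}\le1$. If $U$ is the complement of $S$, then $U\cap Uy$ is the complement of $S\{1,y\}$. Following Babai and Erd\H{o}s \cite{BE}, we use this to complete a covering.

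The letter $\chi$ always denotes an irreducible character, and $R_\chi(x)=|\chi(x)|/\chi(1)$. For a probability measure $\mu$ on a finite group $G$ put $\|\mu\|^2=\sum_x\mu(x)^2$ and
\[
\lambda_\chi(\mu)=\E\,\chi(X'X^{-1})/\chi(1),
\]
where $X,X'$ are independent with law $\mu$. We identify a set with the uniform measure on it. The number $\chi(1)\lambda_\chi(\mu)$ is the squared Hilbert--Schmidt norm of the Fourier transform of $\mu$ at $\chi$. Hence $0\le\lambda_\chi(\mu)\le1$, and by Plancherel and Cauchy--Schwarz,
\begin{equation}\label{planch}
\frac{|G|}{|{\rm supp}\,\mu|}\le|G|\,\|\mu\|^2=\sum_\chi\chi(1)^2\lambda_\chi(\mu).
\end{equation}
Let $X_i$ be independent with laws $\mu_i$, and for $g\in G^k$ let $\mu_g$ be the law of $X_0g_1X_1\cdots g_kX_k$. Averaging over $g_k,\ldots,g_1$ in turn and using Schur's lemma, we get
\begin{equation}\label{frob}
\E_g\,\lambda_\chi(\mu_g)=\prod_i\lambda_\chi(\mu_i).
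\end{equation}
This is the generalized Frobenius formula of \cite{GLPS}. The idea of combining it with character bounds comes from \cite{GLPS,Lif}.

For $\emptyset\ne U\subseteq G$, let $e(U,x)$ be the average of $|U\cap Uy|/|U|$ over $y\in x^G$. For independent uniform $u,u'\in U$ we have
\begin{equation}\label{edge}
\P(u^{-1}u'\in x^G)=|x^G|\,e(U,x)/|U|.
\end{equation}
Expanding the indicator function of $x^G$ in characters gives
\begin{equation}\label{exp}
e(U,x)\le\sum_\chi w_\chi R_\chi(x),\quad\mbox{where }\;
w_\chi=\frac{|U|}{|G|}\chi(1)^2\lambda_\chi(U)\;\mbox{ and }\;\sum_\chi w_\chi=1.
\end{equation}

We need two results on characters throughout. By Larsen and Tiep \cite{LT}, there is an absolute constant $c_1\in(0,1)$ such that, for $G$ simple of Lie type,
\begin{equation}\label{lt}
R_\chi(x)\le\chi(1)^{-c_1\log|x^G|/\log|G|}.
\end{equation}
By Liebeck and Shalev \cite{LS2,LS3}, for each fixed $t>0$,
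\begin{equation}\label{zeta}
\sum_{\chi\ne1}\chi(1)^{-t}\to0
\end{equation}
as $G$ runs over alternating groups or simple groups of Lie type whose degree or rank tends to infinity. Constants implied by $O(\cdot)$ are absolute. The inequalities of Han, Hoeffding and McDiarmid can be found in \cite{BLM}.

\medskip

We deal first with groups of bounded rank.

\begin{theorem}\label{bounded}
If $G$ is a finite simple group of Lie type of rank $r$ and $|A|\ge2$, then $N(A)\le L+\log_2L+c(r)$, where $c(r)$ depends only on $r$.
\end{theorem}

\pf By \cite{LaSe}, nontrivial character degrees are at least $|G|^\g$ for some $\g=\g(r)>0$, and hence so are nontrivial class sizes. So (\ref{lt}) gives $\rho=\rho(r)\in(0,1)$ with $R_\chi(x)\le|G|^{-\rho}$ for $x\ne1$, $\chi\ne1$. By (\ref{lns}) we may assume that $L$, and therefore $|G|\ge2^L$, is large in terms of $r$. Then for $\chi\ne1$,
\[
\lambda_\chi(A)\le|A|^{-1}+|G|^{-\rho}\le|A|^{-1}(1+|G|^{-\rho/2}).
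\]
With $k=\lceil L\rceil+3$ this gives $\sum_{\chi\ne1}\chi(1)^2\lambda_\chi(A)^k\le2|A|^{-3}$. By (\ref{planch}) and (\ref{frob}), there is a set of cost at most $k$ whose complement has density $u$ with $2u\le|A|^{-1}$.

By (\ref{exp}), a suitable further factor $\{1,y\}$ of cost $1$ replaces $u$ by at most $u(u+|G|^{-\rho})$. While $u\ge|G|^{-\rho}$, this replaces $2u$ by at most its square. So $u\le|G|^{-\rho}$ after $\lceil\log_2L\rceil$ steps. Each later step multiplies $u$ by at most $2|G|^{-\rho}\le|G|^{-\rho/2}$, and after $\lceil2/\rho\rceil$ of these the complement is empty. \hal
\medskip

In unbounded rank the characters of small degree must be treated separately. We state the argument in a form which also applies to alternating groups.

\begin{prop}\label{sep}
For every $\e\in(0,1)$ there is $K$ with the following property. Suppose that $\sum_{\chi\ne1}\chi(1)^{-1}\le\frac12$, that $K/L\le\rho\le1$, and that $R_\chi(a^{-1}a')\le\chi(1)^{-\rho}$ for all $\chi$ and all distinct $a,a'\in A$. If $S\subseteq G$ and $|S|\ge|G|^{1-\tau}$ with $0\le\tau\le1$, then $ST=G$ for some $T$ of cost at most $(\tau+2\e)L$.
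\end{prop}

\pf Take $K$ large in terms of $\e$, and note that $|G|\ge2^L\ge2^K$. Put $k=\lceil(\tau+\e)L\rceil$ and $D=|G|^{\e/20}$. The function
\[
\phi(t)=\log\left(|A|^{-1}+(1-|A|^{-1})e^{-\rho t}\right)
\]
is convex and decreasing, $\phi(0)=0$, and $\lambda_\chi(A)\le e^{\phi(\log\chi(1))}$. Also
\[
e^{\phi(\log D)}\le|A|^{-1}+|A|^{-\e K/20}\le|A|^{-1+\e/4},
\]
so $e^{k\phi(\log D)}\le|G|^{-\tau-\e/2}\le D^{-10}$. Thus $\lambda_\chi(A)^k\le|G|^{-\tau-\e/2}$ if $\chi(1)>D$. By convexity, $\lambda_\chi(A)^k\le\chi(1)^{-10}$ if $\chi(1)\le D$.

Apply (\ref{frob}) with $\mu_0=S$ and $\mu_1=\cdots=\mu_k=A$, and consider
\[
\Sigma_1=\sum_{1<\chi(1)\le D}\chi(1)^2\lambda_\chi(\mu_g)^{1/2},\qquad
\Sigma_2=\sum_{\chi(1)>D}\chi(1)^2\lambda_\chi(\mu_g).
\]
We have $\E\Sigma_1\le\sum_{\chi\ne1}\chi(1)^{-3}\le\frac18$. Since $\sum_\chi\chi(1)^2\lambda_\chi(S)=|G|/|S|$, we also have $\E\Sigma_2\le|G|^{-\e/2}$. Fix $g$ with $\Sigma_1\le\frac12$ and $\Sigma_2\le2|G|^{-\e/2}$. Fourier inversion gives $|G|\mu_g=1+f_1+f_2$, where $|f_1|\le\Sigma_1$ pointwise and $|f_2|^2$ has mean $\Sigma_2$. On the complement $U$ of $Sg_1A\cdots g_kA$ we must have $|f_2|\ge\frac12$. Hence $|U|\le8|G|^{1-\e/2}\le|G|^{1-\e/3}$.

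Let $1\ne x\in A$ and $M=|G|^{\e/12}$. Then $\sum_{\chi(1)\le M}\chi(1)^2\le2M^3$ and $M^\rho\ge2^{\e K/12}\ge9$. By (\ref{exp}), every nonempty $U'\subseteq U$ satisfies
\[
e(U',x)\le2M^3|G|^{-\e/3}+M^{-\rho}\le3M^{-\rho}\le M^{-\rho/2}.
\]
So $\lceil24/(\e\rho)\rceil$ suitable factors $\{1,y\}$ with $y\in x^G$ make the complement empty. The total cost is at most $(\tau+\e)L+24L/(\e K)+2\le(\tau+2\e)L$. \hal

\begin{cor}\label{liesmall}
Part {\rm (i)} of the Main Theorem holds for groups of Lie type.
\end{cor}

\pf If $|A|\le\kappa(G)^\d$ then $L\ge1/\d$, so Theorem \ref{bounded} covers groups of bounded rank. In large rank, (\ref{lt}) and (\ref{zeta}) allow us to apply Proposition \ref{sep} with $S=\{1\}$, $\tau=1$ and $\rho=c_1\log\kappa(G)/\log|G|$, since $\rho L\ge c_1/\d$. \hal
\medskip

For larger sets we need the correct constant in (\ref{lt}). Let $G=\tilde G/Z(\tilde G)$ be a simple classical group, where $\tilde G$ is $SL(V)$, $SU(V)$, $Sp(V)$ or $\Omega(V)$ and $V$ has dimension $n$ over a field of order $q$. (In characteristic $2$, odd-dimensional orthogonal groups are regarded as symplectic.) For $x\in G$, let $\nu(x)$ be the codimension of the largest eigenspace of a lift of $x$, over the algebraic closure. In the next two results $s=\nu(x)\ge1$, and $o(1)$ denotes a quantity tending to $0$ with $s/n$, uniformly in $G$ and $x$. We use the standard estimates
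\begin{equation}\label{class}
|x^G|\ge|G|^{c_2s/n},\qquad|x^G|=|G|^{(2+o(1))s/n},
\end{equation}
the first of which holds for all $x$, with $c_2>0$ absolute; see \cite[Proposition 3.4]{LSS} and \cite[Section 6]{LT}.

\begin{lem}\label{moment}
At most $|G|^{(2+o(1))s/n}$ elements $y\in G$ have $\nu(y)=s$. If $k$ is a positive integer and $\s=ks/n\le1$, then, uniformly in $k$,
\[
\sum_\chi\chi(1)^2R_\chi(x)^{2k}\le|G|^{(1-\s)^2+o(1)}.
\]
\end{lem}

\pf In the linear case put $I=GL(V)$ and $Q=q$. Otherwise let $I$ be the full isometry group and $Q=q^{1/2}$. Both $|G|$ and $|\tilde G|$ are $Q^{n^2+O(n)}$. For $y\in I$ let $\ell(y)$ be the rank of $y-1$. We may assume that $s<n/2$. Then the largest eigenspace of a lift $\tilde x$ is defined over the ground field, and is not totally isotropic if there is a form. So $\tilde x$ is a scalar multiple of some $x_0\in I$ with $\ell(x_0)=s$.

We claim that if $y\in I$ and $\ell(y)=t$, then
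\begin{equation}\label{step}
\#\{c\in I:\ \ell(c)=s,\ \ell(yc)=t+d\}\le Q^{s(n+t)+d(n-t)+O(s^2)}.
\end{equation}
Let the row spaces of $c-1$ and $y^{-1}-1$ meet in dimension $i$, and their column spaces in dimension $j$. The difference of these matrices has rank $\ell(yc)$. It factors through a space of dimension $s+t$ as a product of two maps of ranks $s+t-i$ and $s+t-j$. Sylvester's inequality gives $t+d\ge s+t-i-j$, that is, $i+j\ge s-d$.

By counting bases, at most $q^{sn-i(n-t)}$ subspaces of dimension $s$ meet a given $t$-space in dimension $i$. At most $q^{s^2}$ matrices of rank $s$ have given row and column spaces. Summing over $i,j\le s$ proves (\ref{step}) in the linear case. In the other cases $\ker(z-1)={\rm im}(z-1)^\perp$ for all $z\in I$. So the row space determines the column space and $i=j$, and (\ref{step}) follows again. The case $y=1$, $d=s$ gives the first assertion.

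The sum in the lemma is at most the corresponding sum for $\tilde G$. By the Frobenius formula the latter is $|\tilde G|\,\P(c_1\cdots c_{2k}=1)$, where the $c_i$ are independent random $\tilde G$-conjugates of $\tilde x$ for $i\le k$, and of $\tilde x^{-1}$ for $i>k$. The scalars cancel, so we may replace $\tilde x$ by $x_0$.

Given a solution of $c_1\cdots c_{2k}=1$, put $t_i=\ell(c_1\cdots c_i)$ and $d_i=t_i-t_{i-1}$. Then $|d_i|\le s$ and $t_i\le s\min(i,2k-i)$, so $\sum t_i\le sk^2$. Since $t_0=t_{2k}=0$ and $t_i^2-t_{i-1}^2=2d_it_{i-1}+d_i^2$, we also have
\[
\sum_id_i(n-t_{i-1})=\tfrac12\sum_id_i^2\le ks^2.
\]
By (\ref{step}), the number of solutions is therefore at most
\[
(2s+1)^{2k}\,Q^{2ksn+k^2s^2+O(ks^2)}=|G|^{2\s+\s^2+o(1)}.
\]
The total number of tuples $(c_i)$ is at least $|x^G|^{2k}=|G|^{4\s+o(1)}$, and the result follows. \hal

\begin{theorem}\label{char}
For every $\e\in(0,1)$ there is $\a>0$ such that, if $G$ is a simple classical group of dimension $n$ and $x\in G$ has $1\le s=\nu(x)\le\a n$, then
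\begin{itemize}
\item[{\rm (a)}] $R_\chi(x)\le\chi(1)^{-(1-\e)s/n}$ for all $\chi$;
\item[{\rm (b)}] $e(U,x)\le|G|^{-(1-\e)s/n}$ whenever $1\le|U|\le|G|^\a$.
\end{itemize}
\end{theorem}

\pf (a) We follow the strategy of \cite{LT}, which deduces character bounds from mixing, with Lemma \ref{moment} as the new input. By Guralnick, Larsen and Tiep \cite[Theorem 1.3]{GLT}, there is $\g=\g(\e)>0$ such that $|\chi(y)|\le\chi(1)^{\e/2}$ whenever $|C_G(y)|\le|G|^\g$. Take $k=\lfloor n/s\rfloor$, so that the sum in Lemma \ref{moment} is $|G|^{o(1)}$. It suffices to show that $R_\chi(x)^k\le\chi(1)^{\e-1}$. This is immediate if $\chi(1)\ge|G|^{\g/3}$.

Suppose that $1<\chi(1)<|G|^{\g/3}$. Let $y$ be a product of $k$ independent random conjugates of $x$. Its law $\mu$ has $\|\mu\|^2=|G|^{-1+o(1)}$ by (\ref{planch}). By (\ref{zeta}) the group $G$ has $|G|^{o(1)}$ classes, so at most $|G|^{1-\g+o(1)}$ elements have centralizer larger than $|G|^\g$. By Cauchy--Schwarz, $y$ is such an element with probability at most $|G|^{-\g/3}$. Hence
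\[
R_\chi(x)^k=|\E\chi(y)|/\chi(1)\le\chi(1)^{\e/2-1}+|G|^{-\g/3}\le2\chi(1)^{\e/2-1}.
\]
This is enough, since $\chi(1)\to\infty$ as $n\to\infty$.

(b) Take $k=\lfloor\e n/s\rfloor$, so that $\s=\e+o(1)$. By (\ref{exp}), Jensen's inequality and Lemma \ref{moment},
\[
e(U,x)^{2k}\le\sum_\chi w_\chi R_\chi(x)^{2k}\le|G|^{\a-2\s+\s^2+o(1)}\le|G|^{-2\s(1-\e)}
\]
when $\a$ is small. Now take $2k$-th roots. \hal
\medskip

The exponent in (a) is asymptotically optimal: $SL_n(2)$ has an irreducible character of degree $2^n-2$ with value $2^{n-1}-2$ on transvections. For earlier sharp bounds, under conditions on the centralizer of $x$, see \cite{BLST}.

Decreasing $\a$ if necessary, we deduce from (b), (\ref{edge}) and Lemma \ref{moment} that if $|A|\le|G|^\a$ and $a,a'$ are independent and uniform in $A$, then
\begin{equation}\label{near}
\P(\nu(a^{-1}a')=s)\le|G|^{(1+2\e)s/n}/|A|\qquad(0\le s\le\a n).
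\end{equation}

\begin{theorem}\label{lie}
Part {\rm (ii)} of the Main Theorem holds.
\end{theorem}

\pf Let $0<\e<\frac18$, and take $\a$ as above and $\d$ as in Corollary \ref{liesmall}. By Theorem \ref{bounded}, (\ref{lns}) and Corollary \ref{liesmall}, we may assume that $G$ is classical, that $n$ and $L$ are large in terms of $\e$, and that $|A|>\kappa(G)^\d$. By (\ref{class}), the last condition implies that $L\le n/(c_2\d)$ and that $|A|$ is exponentially large in $n$.

Put $s_0=(1-3\e)n/L\le\a n$. If $\nu(x)\ge s_0$ then $R_\chi(x)\le\chi(1)^{-(1-4\e)/L}$. This follows from Theorem \ref{char}(a) when $\nu(x)\le\a n$, and from (\ref{lt}) and (\ref{class}) otherwise. By (\ref{near}) and Theorem \ref{char}(a), the pairs with $\nu(a^{-1}a')<s_0$ contribute to $\lambda_\chi(A)$ at most
\[
\frac1{|A|}\sum_{0\le s<s_0}\left(|G|^{1+2\e}\chi(1)^{-(1-\e)}\right)^{s/n}
\le2|A|^{-\e}\chi(1)^{-(1-4\e)/L},
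\]
since the progression has ratio at least $|G|^{1/(2n)}\ge2$. Thus
\[
\lambda_\chi(A)\le(1+2|A|^{-\e})\,\chi(1)^{-(1-4\e)/L}.
\]
Take $k=\lceil(2+\e)L/(1-4\e)\rceil$. As $n$ is large, $(1+2|A|^{-\e})^k\le2$, and (\ref{zeta}) gives
\[
\sum_{\chi\ne1}\chi(1)^2\lambda_\chi(A)^k\le2\sum_{\chi\ne1}\chi(1)^{-\e}\le\e.
\]
By (\ref{planch}) and (\ref{frob}), some product $S$ of $k$ conjugates of $A$ has size at least $(1-\e)|G|$. Then $S^2=G$, so $N(A)\le2k$. It remains to rescale $\e$. \hal
\medskip

The same estimates prove the Fast Growth Conjecture of \cite{GLPS} for groups of Lie type. This was known in bounded rank and for very small sets (see \cite{GLPS}), and the case of normal $A$ is treated in \cite{DMP}.

\begin{cor}\label{fast}
For every $\e>0$ there is $\d>0$ such that, if $G$ is a finite simple group of Lie type and $A,B$ are nonempty subsets of size at most $|G|^\d$, then $|BA^g|\ge|B||A|^{1-\e}$ for some $g\in G$.
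\end{cor}

\pf We may assume that $\e<\frac18$ and $|A|\ge2$, so $|G|\ge2^{1/\d}$. For independent uniform $a,a'\in A$, $b,b'\in B$ and $g\in G$, we have $\P(ba^g=b'a'^g)=\E\,e(B,a^{-1}a')/|B|$. By (\ref{planch}), and after rescaling $\e$, it suffices to show that $\E\,e(B,a^{-1}a')\le|A|^{-1+5\e}$.

The pairs with $a=a'$ contribute $|A|^{-1}$. Since $e(B,x)\le|B|/|x^G|$, the pairs for which $a^{-1}a'$ has at least $|G|^\g$ conjugates contribute at most $|A|^{-1}|G|^{2\d-\g}$. For a suitable $\g=\g(\e)>0$, the only pairs left are those where $G$ is classical, $n$ is large in terms of $\e$, and $1\le\nu(a^{-1}a')\le\a n$. A probability is at most its $(1-4\e)$-th power. So by (\ref{near}) and Theorem \ref{char}(b), these pairs contribute at most $|A|^{-1+4\e}\sum_{s\ge1}|G|^{-\e s/n}$. For small $\d$ the total is at most $2^\e|A|^{-1+4\e}$, as required. \hal
\medskip

For alternating groups the conjecture is false. Let $A$ be the class of double transpositions in $G=A_n$, fix $\d>0$, and put $k=\lfloor\d n/5\rfloor$ with $n$ large. Each element of $A^k$ has the form $(i_1\,j_1)\cdots(i_t\,j_t)$ with $t\le2k$ and $j_1<\cdots<j_t$, so $|A^k|\le2^nn^{2k}$. Hence one of the sets $B=A^j$ with $0\le j<k$ satisfies $|BA|\le2^{n/k}n^2|B|\le c(\d)|A|^{1/2}|B|$, although $|A|,|B|\le n^{4k}\le|G|^\d$. This example also contradicts the alternating case of \cite[Theorem 1.1]{DMP} as stated in the arXiv version, where the upper bound in Proposition 2.3 fails for this class. We do not use that theorem.

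\medskip

The remainder of the paper proves part (i) for $G=A_n$. As $\kappa(A_n)\le n^3$, we must show that $N(A)/L\to1$ along every sequence of pairs $(n,A)$ with $2\le|A|=n^{o(1)}$. Fix such a sequence. Asymptotic statements now refer to it, and inequalities are asserted for all sufficiently late terms. Note that $n\to\infty$, $n=o(L)$ and $|G|=e^{O(n)}n^n$. Permutations act on the right of $[n]=\{1,\ldots,n\}$.

Independent random conjugates no longer suffice. For instance, if $A=A_m$ with $m$ a large constant, then $2L$ random conjugates of $A$ usually have a common fixed point. We shall first reach size $|G|^{1-\eta}$ by a truncated second moment argument, and then complete the covering at small cost. The first step needs the following estimate.

\begin{lem}\label{return}
Let $c_1,\ldots,c_k$ be independent random elements of $A_n$, each uniform on a conjugacy class. Let $M$ be the number of points fixed by $c_1\cdots c_k$ but not by every $c_i$. Then $\P(M\ge t)\le e^{46n}n^{-t/12}$ for all $t>0$.
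\end{lem}

\pf Let $c_i$ move $s_i$ points, and suppose first that $\sum s_i\le3n^{3/2}$. Put $P_i=c_1\cdots c_i$. At time $i$ consider the arcs $(uP_{i-1},u)$ with $uP_{i-1}\ne u$, and call such an arc {\it realized} if $c_i$ maps $uP_{i-1}$ to $u$. Each point $u$ counted by $M$ gives a realized arc at some time. Let $Y_i$ be the largest number of pairwise disjoint realized arcs at time $i$. Each arc meets at most two others, so $M\le3\sum Y_i$.

Condition on $c_1,\ldots,c_{i-1}$. A given set of $y\ge1$ disjoint arcs is realized with probability at most
\[
\frac{2s_i^y}{n(n-1)\cdots(n-2y+1)}\le\frac{2s_i^y}{(n/e)^{2y}}\le(15s_i/n^2)^y.
\]
Hence the conditional expectation of $(1+\sqrt n)^{Y_i}=\sum_y\binom{Y_i}{y}n^{y/2}$ is at most $\sum_y\binom ny(15s_i/n^{3/2})^y\le\exp(15s_i/\sqrt n)$. It follows that $\E\,n^{M/6}\le e^{45n}$, and $\P(M\ge t)\le e^{45n}n^{-t/6}$.

If $\sum s_i>3n^{3/2}$, let $j$ be least with $s_1+\cdots+s_j\ge n^{3/2}$. Then $M\le M'+M''$, where $M'$ is defined like $M$ for the sequence $c_1,\ldots,c_j,(c_{j+1}\cdots c_k)$, and $M''$ counts the common fixed points of $c_1,\ldots,c_j$. The first case applies to $M'$ once we condition on the class of the last term. The supports of the $c_i$ are independent uniform subsets of sizes $s_i$, so $\P(M''\ge t)\le2^ne^{-t\sqrt n}\le2^nn^{-t/6}$. Applying both bounds with $t/2$ gives the result. \hal

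\begin{lem}\label{grow}
Fix $\theta\in(0,\frac14]$ with $1/\theta$ an integer. There is $S\subseteq G$ with $\cost(S)\le L+1/\theta$ and $|S|\ge n^{(1-14\theta)n}$.
\end{lem}

\pf Put $k=\lceil\theta L\rceil$. For $1\le i\le k$ choose $g_i\in G$ and $X_i,X_i'\in A$ uniformly and independently. Set
\[
W=g_1X_1\cdots g_kX_k,\qquad W'=g_1X_1'\cdots g_kX_k',\qquad h_i=g_1X_1\cdots g_{i-1}X_{i-1}g_i.
\]
The variables $h_i,X_i,X_i'$ are again uniform and independent. We have $W'W^{-1}=c_1\cdots c_k$, where $c_i=h_iX_i'X_i^{-1}h_i^{-1}$.

For $a\in A$ and $J\subseteq[n]$, define $\iota(a,J)\in[0,\log|A|]$ so that $e^{-\iota(a,J)}$ is the proportion of elements of $A$ agreeing with $a$ on $J$. Then $\E\,\iota(X_i,Jh_i)$ is the average entropy of the restriction of $X_i$ to a set of size $|J|$. By Han's inequality this is at least $(|J|/n)\log|A|$. Let $\mathcal E$ be the event, depending only on the $g_i$ and $X_i$, that
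\[
\sum_i\iota(X_i,Jh_i)\ge(|J|/n-\theta)\,k\log|A|\quad\mbox{for all }J\subseteq[n].
\]
By Hoeffding's inequality, $\mathcal E$ fails with probability at most $2^ne^{-2\theta^2k}\le\frac12$, since $n=o(k)$.

The element $c_i$ fixes $J$ pointwise exactly when $X_i'$ agrees with $X_i$ on $Jh_i$. So, given $g_i$ and $X_i$ satisfying $\mathcal E$, the probability that every $c_i$ fixes $J$ pointwise is
\[
\exp\Bigl(-\sum_i\iota(X_i,Jh_i)\Bigr)\le|G|^{-\theta(|J|/n-\theta)}=e^{O(n)}n^{-\theta|J|+\theta^2n}.
\]
Let $F$ be the number of common fixed points of the $c_i$. Summing over $J$ gives $\E(n^{\theta F}1_{\mathcal E})\le e^{O(n)}n^{\theta^2n}$. The number of fixed points of $W'W^{-1}$ is $F+M$, and Lemma \ref{return} applies to $M$ when we condition on the $X_i$ and $X_i'$. Hence
\[
\E\bigl(n^{\theta\,\fix(W'W^{-1})}1_{\mathcal E}\bigr)\le n^{12\theta^2n}\,\E(n^{\theta F}1_{\mathcal E})+n^{\theta n}\,\P(M\ge12\theta n)\le e^{O(n)}n^{13\theta^2n}.
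\]
At least a third of all $g\in G^k$ satisfy $\P(\mathcal E\mid g)\ge\frac14$. By Markov's inequality we may fix one of them for which the last bound holds conditionally on $g$, up to a factor $4$. Let $\mu$ be the law of $W$ given $g$ and $\mathcal E$. Its support has cost at most $k$, and independent $Y,Y'$ with law $\mu$ satisfy
\begin{equation}\label{fixmom}
\E\,n^{\theta\,\fix(Y'Y^{-1})}\le e^{O(n)}n^{13\theta^2n}.
\end{equation}

Now let $\chi$ be an irreducible character of $S_n$, and let $x$ have $f$ fixed points. On the subgroup $S_{n-f}\times S_f$ stabilizing the support of $x$, which has index at most $2^n$, the character $\chi$ is a sum of at most $2^n$ irreducible characters $\varphi\otimes\psi$. Larsen and Shalev \cite{LaSh} proved that $|\varphi(x)|\le\varphi(1)^{1/2+o(1)}$, uniformly for fixed-point-free $x\in S_m$ and irreducible $\varphi$, as $m\to\infty$. Hence $|\varphi(x)|\le n^{o(n)}\varphi(1)^{1/2}$, this being trivial if $n-f\le\sqrt n$. As $\varphi(1)\psi(1)\le\chi(1)$ and $\psi(1)\le n^{f/2}$, we get $|\chi(x)|\le n^{o(n)}\chi(1)^{1/2}n^{f/4}$. Therefore
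\[
R_\chi(x)\le R_\chi(x)^{4\theta}\le n^{o(n)}\,n^{\theta f}\chi(1)^{-2\theta}.
\]
By (\ref{fixmom}), $\lambda_\chi(\mu)\le n^{13\theta^2n+o(n)}\chi(1)^{-2\theta}$. There are at most $2^n$ characters, so
\[
\sum_\chi\chi(1)^2\lambda_\chi(\mu)^{1/\theta}\le n^{13\theta n+o(n)}.
\]
Apply (\ref{planch}) and (\ref{frob}) in $S_n$ to $1/\theta$ copies of $\mu$. Restricting the translating elements to $A_n$ multiplies the average by at most $2^{1/\theta}$. We obtain a measure on $A_n$ whose support has cost at most $k/\theta$ and size at least $n^{(1-13\theta-o(1))n}$. \hal
\medskip

For the second step, fix $\b\in(0,\frac1{10})$ and put $\eta=\b^2/10$. Call a subset of $G$ {\it dense} if it has at least $n^{(1-\eta)n}$ elements. Let $t=\lceil\b n\rceil$, and let $B$ be the set of elements of $G$ moving at most $t$ points. Put $m=\lceil n^\b\rceil$. By a {\it layer} we mean a subgroup $\prod_j\Alt(\Delta_j)$, where the $\Delta_j$ are disjoint sets with $m\le|\Delta_j|\le2m$.

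\begin{lem}\label{layers}
There are layers $H_1,H_2$ such that $SH_1H_2BH_1$ meets $U$ for all dense sets $S$ and $U$.
\end{lem}

\pf Put $p=\lfloor n/m\rfloor$. Choose $Z\subseteq\Z/p\Z$ of size $m$ on which every nontrivial character has average of modulus at most $m^{-1/3}$. A random choice works, by Hoeffding's inequality and because $m^2=o(p)$. Identify a set $\Omega$ of $pm$ points with $\Z/p\Z\times Z$. Give $(v,z)$ the colour $c(v,z)=v+z$, and give the fewer than $m$ remaining points the colour $0$. Let $H_1$ be the layer defined by the fibres $\{v\}\times Z$, and $H_2$ the layer defined by the colour classes.

Suppose that $E\subseteq\Omega$ and $|E|\ge nm^{-1/3}$. Let $u,u'\in E$ and $h\in H_1$ be uniform and independent. The law $\pi$ of the first coordinate of $u$ has $\|\pi\|^2\le m/|E|$. If $u,u'$ are distinct points of one fibre, then $c(uh)\ne c(u'h)$. If they lie in different fibres, then the second coordinates of $uh,u'h$ are independent and uniform in $Z$. So by Parseval's identity,
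\[
\P\bigl(c(uh)=c(u'h)\bigr)\le\frac1{|E|}+\|\pi*Z\|^2\le\frac1{|E|}+\frac1p+\frac{m^{1/3}}{|E|}\le\frac{1+2m^{-1/3}}p.
\]
By Jensen's inequality, the conditional entropy satisfies
\begin{equation}\label{ent}
{\bf H}\bigl(c(uh)\mid h\bigr)\ge\log p-2m^{-1/3}.
\end{equation}

Next we need a variant of the Sauer--Shelah lemma. Put $D=2n^{1-\b/3}$. Say that $X\subseteq[n]^l$ {\it branches} on $I\subseteq[l]$ if it has a nonempty subset $X'$ with the following property: for all $i\in I$ and $x\in X'$, the members of $X'$ which agree with $x$ before coordinate $i$ take at least $D$ values at $i$. Then
\[
|X|\le\sum_In^{|I|}D^{l-|I|},
\]
the sum being over those $I$ on which $X$ branches. To see this, use induction on $l$, splitting $X$ into slices according to the first coordinate. Suppose that exactly $j\ge1$ slices branch on $I'\subseteq\{2,\ldots,l\}$. If $j<D$, we use the fact that $X$ branches on $I'$. If $D\le j\le n$, then $X$ branches on $I'\cup\{1\}$. In either case the corresponding term of the sum is at least $jn^{|I'|}D^{l-1-|I'|}$, as required.

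Regard a dense set $S$ as a subset of $[n]^n$. It branches on some $I$ with $n^{-\eta n}\le2^n(D/n)^{n-|I|}$, and so $n-|I|\le\b n/3$. Choose a random element $s$ of the corresponding subset $S'$ by choosing the images $s_1,\ldots,s_n$ of $1,\ldots,n$ in turn. Each $s_i$ is uniform among the values which extend to an element of $S'$, except that for $i\in I$ we allow only values in $\Omega$. This leaves at least $D-m\ge nm^{-1/3}$ choices when $i\in I$. For an independent uniform $h\in H_1$, the chain rule and (\ref{ent}) give
\[
{\bf H}\bigl((c(s_ih))_{i\in I}\bigr)\ge\sum_{i\in I}{\bf H}\bigl(c(s_ih)\mid h,s_1,\ldots,s_{i-1}\bigr)\ge|I|\log p-o(n).
\]
Thus the vectors in $(\Z/p\Z)^n$ which agree on $I$ with $(c(ix))_{i\in[n]}$ for some $x\in SH_1$ form a set of density $e^{-o(n)}$. The same holds for $U$, with its own set $I$.

By McDiarmid's inequality, applied to the Hamming distance from one of them, two sets of density $e^{-o(n)}$ in $(\Z/p\Z)^n$ are at distance $o(n)$. So there are $x\in SH_1$ and $y\in UH_1$ such that $x^{-1}y$ preserves the colours of all but $2\b n/3+o(n)$ points. Its restriction to the points whose colours it preserves extends to a colour-preserving permutation. Altering this by at most one transposition in each colour class, we obtain an element of $H_2$ which differs from $x^{-1}y$ in at most $2\b n/3+o(n)+2p\le t$ points. Hence $y\in xH_2B$, and the lemma follows. \hal

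\begin{theorem}\label{small}
For every $\e>0$ there is $\d>0$ such that, if $G$ is a finite simple group and $2\le|A|\le\kappa(G)^\d$, then $N(A)\le(1+\e)L$.
\end{theorem}

\pf For small $\d$ the hypothesis excludes any given finite set of groups. By Corollary \ref{liesmall} it remains to treat the above sequence of alternating groups. Lemma \ref{grow} provides a dense set $S$ of cost $(1+o(1))L$. As $\b$ is arbitrary, it suffices to find $T$ of cost $O(\b L)$ with $ST=G$. As in \cite{Lif}, we distinguish between large and small supports. Let $A_1$ be a maximal subset of $A$ whose members pairwise differ in more than $n^{\b/2}$ points.

Suppose first that $|A_1|\ge|A|^{1/2}$. The bound of M\"uller and Schlage-Puchta \cite{MSP}, in the form \cite[Theorem 2.2]{Lif}, states that $R_\chi(x)\le\chi(1)^{-cs/(n\log n)}$ for all irreducible characters of $A_n$, where $x$ moves $s$ points, $n$ is large and $c>0$ is absolute. By (\ref{zeta}) and since $n=o(L)$, Proposition \ref{sep} applies to $A_1$ with $\rho=1/n$, $\tau=\eta$ and $\e=\b$. It gives $T$ of cost at most $(\eta+2\b)\cdot2L\le6\b L$.

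Now suppose that $|A_1|<|A|^{1/2}$. By maximality, some $a\in A_1$ differs in at most $n^{\b/2}$ points from each of at least $|A|^{1/2}$ elements of $A$. So at least $|A|^{1/2}$ elements of $a^{-1}A$ are supported on one set of size at most $|A|n^{\b/2}\le m$. Conjugating these into $\Alt(\Delta)$ and applying (\ref{lns}) there, we find that
\[
\cost(\Alt(\Delta))=O\left(\frac{|\Delta|\log|\Delta|}{n\log n}\,L\right)\quad\mbox{whenever }|\Delta|\ge m.
\]
In particular every layer has cost $O(\b L)$.

For two-element sets we argue as in \cite{LNS}. Take $1\ne x\in A$ and a $3$-cycle $w$ not commuting with $x$. Then $[x,w]$ is a nontrivial element of a natural subgroup $A_6$, so each double transposition $z$ is a product of boundedly many conjugates of $x^{\pm1}$. Hence $\cost\{1,z\}=O(1)$, and $\cost\{1,y\}=O(n)=o(L)$ for every $y\in G$.

To bound the cost of $B$ we use a concentrator, obtained by Pinsker's random construction \cite{Pin}. Let $\Delta$ be the union of disjoint sets $\Delta_1,\Delta_2$ of sizes $2t,3t$. Join each point outside $\Delta$ to $d$ independent random points of $\Delta_2$. The probability that some set of $j$ points outside $\Delta$, with $1\le j\le t$, has at most $j$ neighbours is at most
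\[
\sum_{j=1}^t\binom nj\binom{3t}j\Bigl(\frac j{3t}\Bigr)^{dj}\le\sum_{j\ge1}\bigl(e^2\b^{-1}3^{1-d}\bigr)^j,
\]
which is less than $1$ for a suitable $d=d(\b)$. By Hall's theorem, there is thus a graph with at most $dn$ edges in which any $t$ or fewer points outside $\Delta$ can be matched into $\Delta_2$. Fix a transposition $z_0$ on $\Delta_1$, and put
\[
Y=\Alt(\Delta)\prod_{\{u,v\}}\{1,(u\,v)z_0\},
\]
the product being over the edges in any order. Every set $J$ of at most $t$ points is mapped into $\Delta$ by an element of $Y$: first move $J\cap\Delta$ into $\Delta_1$, and then use the edges of a matching for $J\setminus\Delta$. Therefore $B\subseteq Y\,\Alt(\Delta)\,Y^{-1}$, and $\cost(B)=O(\b L+dn)=O(\b L)$.

So $H_1H_2BH_1$ has cost $O(\b L)$. By Lemma \ref{layers}, the complement $U$ of $SH_1H_2BH_1$ is not dense, and hence $|U|/|G|\le|G|^{-\eta/2}$. The average of $|U\cap Uy|/|G|$ over $y\in G$ is $(|U|/|G|)^2$. So $\lceil\log_2(4/\eta)\rceil$ suitable factors $\{1,y\}$, of total cost $o(L)$, make the complement empty. This gives the required set $T$. \hal
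\medskip

Since $\kappa(G)\to\infty$ with $|G|$, it follows that $G$ is a product of $(1+o(1))\log_2|G|$ conjugates of any subset with at least two elements. This is \cite[Theorem 3]{LNS} with the best possible asymptotic constant.

\begin{thebibliography}{99}

\bibitem{BE} L. Babai and P. Erd\H{o}s, Representation of group elements as short products, {\it Ann. Discrete Math.} {\bf 12} (1982), 27--30.

\bibitem{BLST} R. Bezrukavnikov, M.W. Liebeck, A. Shalev and P.H. Tiep, Character bounds for finite groups of Lie type, {\it Acta Math.} {\bf 221} (2018), 1--57.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, {\it Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{DMP} D. Dona, A. Mar\'oti and L. Pyber, Growth of products of subsets in finite simple groups, arXiv:2401.12128.

\bibitem{GLPS} N. Gill, N. Lifshitz, L. Pyber and E. Szab\'o, Initiating the proof of the Liebeck--Nikolov--Shalev conjecture, arXiv:2408.07800.

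\bibitem{GPSS} N. Gill, L. Pyber, I. Short and E. Szab\'o, On the product decomposition conjecture for finite simple groups, {\it Groups Geom. Dyn.} {\bf 7} (2013), 867--882.

\bibitem{GLT} R.M. Guralnick, M. Larsen and P.H. Tiep, Character levels and character bounds for finite classical groups, {\it Invent. Math.} {\bf 235} (2024), 151--210; arXiv:1904.08070.

\bibitem{LaSe} V. Landazuri and G.M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, {\it J. Algebra} {\bf 32} (1974), 418--443.

\bibitem{LaSh} M. Larsen and A. Shalev, Characters of symmetric groups: sharp bounds and applications, {\it Invent. Math.} {\bf 174} (2008), 645--687.

\bibitem{LT} M. Larsen and P.H. Tiep, Uniform character bounds for finite classical groups, {\it Ann. of Math.} {\bf 200} (2024), 1--70; arXiv:2403.09046.

\bibitem{LNS} M.W. Liebeck, N. Nikolov and A. Shalev, Product decompositions in finite simple groups, {\it Bull. London Math. Soc.} {\bf 44} (2012), 469--472.

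\bibitem{LSS} M.W. Liebeck, G. Schul and A. Shalev, Rapid growth in finite simple groups, {\it Trans. Amer. Math. Soc.} {\bf 369} (2017), 8765--8779.

\bibitem{LS1} M.W. Liebeck and A. Shalev, Diameters of finite simple groups: sharp bounds and applications, {\it Ann. of Math.} {\bf 154} (2001), 383--406.

\bibitem{LS2} M.W. Liebeck and A. Shalev, Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks, {\it J. Algebra} {\bf 276} (2004), 552--601.

\bibitem{LS3} M.W. Liebeck and A. Shalev, Character degrees and random walks in finite groups of Lie type, {\it Proc. London Math. Soc.} {\bf 90} (2005), 61--86.

\bibitem{Lif} N. Lifshitz, Completing the proof of the Liebeck--Nikolov--Shalev conjecture, arXiv:2408.10127.

\bibitem{MSP} T.W. M\"uller and J.-C. Schlage-Puchta, Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks, {\it Adv. Math.} {\bf 213} (2007), 919--982.

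\bibitem{Pin} M.S. Pinsker, On the complexity of a concentrator, {\it Proc. 7th International Teletraffic Congress}, Stockholm, 1973, 318/1--318/4.

\bibitem{Wak} A. Waksman, A permutation network, {\it J. ACM} {\bf 15} (1968), 159--163.

\end{thebibliography}

\end{document}
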